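\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumitem,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label=(\thethm.\arabic*),leftmargin=*}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sL}{\mathscr L}
\newcommand{\sN}{\mathscr N}
\newcommand{\sO}{\mathscr O}
\newcommand{\sQ}{\mathscr Q}
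\newcommand{\sS}{\mathscr S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}

\title{Harmonic metrics on Higgs sheaves and the volume of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the numerical criterion of Greb, Kebekus, Peternell and Taji for the
existence of harmonic metrics on arbitrary normal projective varieties, using
only the Chern numbers of the underlying reflexive sheaf. The second Chern
character of a semistable Higgs sheaf of rank $r$ and degree zero is at most
$(r^3-r)/24$ times Wahl's volume of the singularities in codimension two. The
constant is optimal in every rank, and the Higgs field need not be tame. Tame,
polystable Higgs sheaves that attain the bound are harmonic. For varieties that
are log canonical in codimension two, the original criterion holds unchanged.
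Every weighted homogeneous surface singularity that is not log canonical gives
counterexamples to both of its implications.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result of this paper}

Thanks to Corlette, Donaldson, Hitchin and Simpson, one can decide algebraically
whether a Higgs bundle on a projective manifold carries a harmonic metric: it has
to be polystable, and two Chern numbers have to vanish \cite{Sim92}. Greb,
Kebekus, Peternell and Taji carried this criterion over to the smooth loci of klt
varieties.

\begin{thm}[{\cite[Thm.~1.2]{GKPT20}}]\label{thm:GKPT}
Let $X$ be a projective klt space of dimension $n\ge2$, with an ample divisor
$H$. A reflexive Higgs sheaf $(\sE,\theta)$ on $X_{\reg}$ comes from a tame,
purely imaginary harmonic bundle with (semi)simple monodromy if and only if it is
(poly)stable and its $\bQ$-Chern characters satisfy
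$\ch_1(\sE)\cdot H^{n-1}=\ch_2(\sE)\cdot H^{n-2}=0$. \qed
\end{thm}

C.~Zhang, S.~Zhang and X.~Zhang have since extended Theorem~\ref{thm:GKPT} to
compact K\"ahler klt spaces \cite{ZZZ26}. Langer proved Bogomolov inequalities
for Higgs sheaves on mildly singular varieties \cite{Lan22b}, and Chen treated
sheaves without Higgs field on arbitrary normal varieties \cite{Che22}. For
Higgs sheaves and worse singularities, one may pass to a resolution and invoke
Mochizuki's theorem \cite{Moc06}, or its K\"ahler version \cite{JL26}. This
presupposes that the Higgs field is tame, and the resulting condition concerns a
parabolic extension that must be adapted to the Higgs field. The numbers in
Theorem~\ref{thm:GKPT} depend on the sheaf alone.

Building on work of Wahl \cite{Wah93}, Langer has recently defined these numbers
for reflexive sheaves on every normal projective variety \cite{Lan22a,Lan26}.
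Both sides of Theorem~\ref{thm:GKPT} therefore make sense for any normal $X$. We
show that their relation is governed by the invariant
\[
v_H(X):=\sum_Z \vol(X,Z)\,(Z\cdot H^{n-2}).
\]
Here $Z$ runs through the components of the singular locus that have codimension
two in $X$, and $\vol(X,Z)$ is Wahl's volume $-P\cdot P$ of the transversal
surface singularity, see Section~\ref{ssec:vol}. The number $v_H(X)$ is
non-negative. It vanishes exactly when $X$ is log canonical in codimension two.

\begin{thm}[Harmonic structures on normal varieties]\label{thm:main}
Let $X$ be a normal projective variety of dimension $n\ge2$, let $H$ be an ample
divisor, and let $(\sE,\theta)$ be a reflexive Higgs sheaf of rank $r$ on
$X_{\reg}$.
\begin{enumerate}
\item\label{il:ineq} If $(\sE,\theta)$ is semistable, then
\[
\Bigl(\ch_2(\sE)-\frac{c_1(\sE)^2}{2r}\Bigr)\cdot H^{n-2}
\le \frac{r^3-r}{24}\,v_H(X).
\]
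\item\label{il:ex} Suppose that $(\sE,\theta)$ is (poly)stable, with
\[
\ch_1(\sE)\cdot H^{n-1}=0\quad\text{and}\quad
\ch_2(\sE)\cdot H^{n-2}=\frac{r^3-r}{24}\,v_H(X).
\]
If $v_H(X)>0$, suppose also that $\theta$ is tame. Then $\sE$ is locally free on
$X_{\reg}$, and $(\sE,\theta)$ comes from a tame, purely imaginary harmonic
bundle with (semi)simple monodromy.
\item\label{il:conv} Suppose that $(\sE,\theta)$ comes from a harmonic bundle on
$X_{\reg}$, subject to no growth condition. Then this harmonic bundle is tame and
purely imaginary, $(\sE,\theta)$ is polystable, and
\[
\ch_1(\sE)\cdot H^{n-1}=0,\qquad
0\le\ch_2(\sE)\cdot H^{n-2}\le\frac{r^3-r}{24}\,v_H(X).
\]
The monodromy is semisimple. It is simple if and only if $(\sE,\theta)$ is
stable.
\end{enumerate}
\end{thm}

If $v_H(X)=0$, then \ref{il:ex} and \ref{il:conv} are converse to each other.
This gives the following result, which applies to all projective log canonical
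spaces and imposes nothing beyond normality in codimension three or more.

\begin{thm}[The log canonical case]\label{thm:lc}
In the setting of Theorem~\ref{thm:main}, assume that $X$ is log canonical in
codimension two. Then the following are equivalent.
\begin{enumerate}
\item\label{il:lc1} The Higgs sheaf $(\sE,\theta)$ is (poly)stable and
$\ch_1(\sE)\cdot H^{n-1}=\ch_2(\sE)\cdot H^{n-2}=0$.
\item\label{il:lc2} The sheaf $\sE$ is locally free on $X_{\reg}$, and
$(\sE,\theta)$ comes from a harmonic bundle with (semi)simple monodromy.
\end{enumerate}
Any such harmonic bundle is tame and purely imaginary. \qed
\end{thm}

The constant in Theorem~\ref{thm:main} cannot be lowered, and among weighted
homogeneous singularities the hypothesis of Theorem~\ref{thm:lc} cannot be
weakened.

\begin{thm}[Optimality]\label{thm:sharp}
Let $(S_0,x)$ be a weighted homogeneous normal surface singularity that is not
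log canonical. There is a polarised normal projective surface $(S,H)$, whose
singularities are $(S_0,x)$ and cyclic quotient points, with the following
properties.
\begin{enumerate}
\item\label{il:s1} For every odd $r$, there is a stable Higgs bundle of rank $r$
on $S_{\reg}$ that has a harmonic metric and satisfies
$\ch_2=\frac{r^3-r}{24}v_H(S)$. If $S_0$ is the cone over a smooth curve defined
by an ample line bundle, this holds for every $r$.
\item\label{il:s2} There is a stable, tame Higgs bundle on $S_{\reg}$ with
$\ch_1\cdot H=\ch_2=0$ that has no harmonic metric.
\end{enumerate}
In particular, both implications of Theorem~\ref{thm:lc} fail on $S$.
\end{thm}

\begin{rem}
Theorem~\ref{thm:sharp} applies to many rational singularities. We do not know
whether \emph{every} surface singularity that is not log canonical occurs in a
counterexample. Proposition~\ref{prop:lc} does show that the extension property
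behind Theorem~\ref{thm:lc} characterises log canonical surfaces. Non-projective
K\"ahler spaces are not treated here.
\end{rem}

\subsection{Application: a nonabelian Hodge correspondence for log canonical
varieties}

Log canonical singularities, such as the cusps of Hilbert modular surfaces, can
carry infinite local monodromy. Unlike in the klt case, a local system on
$X_{\reg}$ then need not extend to any quasi-\'etale cover. The correspondence
of \cite[Thm.~6.3]{GKPT20} holds nevertheless.

\begin{cor}[Nonabelian Hodge correspondence]\label{cor:NAH}
Let $X$ be as in Theorem~\ref{thm:lc}. The category of semisimple local systems
on $X_{\reg}$ is equivalent to the category of polystable reflexive Higgs sheaves
on $X_{\reg}$ with $\ch_1\cdot H^{n-1}=\ch_2\cdot H^{n-2}=0$.
\end{cor}

\subsection{Application: positivity of reflexive differentials}

Bogomolov--Sommese vanishing holds on log canonical varieties \cite{GKKP11}, and
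is well known to fail on cones over curves of higher genus. The volume bounds
this failure.

\begin{cor}[Sharp Bogomolov--Sommese inequality]\label{cor:BS}
Let $X$ and $H$ be as in Theorem~\ref{thm:main}. If
$\sL\subseteq\Omega^{[1]}_X$ is reflexive of rank one and
$c_1(\sL)\cdot H^{n-1}\ge0$, then $c_1(\sL)^2\cdot H^{n-2}\le v_H(X)$. Equality
occurs on the surfaces constructed for Theorem~\ref{thm:sharp}.
\end{cor}

\subsection{Structure of the paper}

Conventions and standard material are found in Section~\ref{sec:not}.

\subsubsection*{Part~\ref*{part:1}}
Section~\ref{sec:harm} states the analytic results that we use. The central
argument is in Section~\ref{sec:ext}. On an orbifold model of a normal surface,
we maximise $\ch_2$ twice: over all extensions of $\sE$, and over those that are
preserved by $\theta$. The first maximum is Langer's number. The second is
subject to Mochizuki's theorems. We bound their difference by the volume. The
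idea of studying extremal extensions by elementary transformations is taken from
\cite[Sect.~1]{Lan26}, where Euler characteristics are optimised and no Higgs
field is present. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Its
passage from surfaces to higher dimension follows \cite{GKPT20}, with a chain of
surfaces in place of the boundedness theorem used there.

\subsubsection*{Part~\ref*{part:2}}
Section~\ref{sec:NAH} derives Corollary~\ref{cor:NAH}. Section~\ref{sec:ex}
contains the examples and the proof of Corollary~\ref{cor:BS}.

\section{Notation and elementary facts}\label{sec:not}

\subsection{Global conventions}

We work over $\bC$. The letter $X$ denotes a normal projective variety of
dimension $n\ge2$, and $H$ an ample Cartier divisor. Reflexive sheaves on
$X_{\reg}$ are algebraic, and are identified with their reflexive extensions to
$X$. For a sheaf of rank $r$, we write $\Delta=c_1^2-2r\ch_2$. Finally, set
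\[
\kappa_r:=\frac{r^3-r}{24}=\frac12\sum_{j=1}^r\Bigl(\frac{r+1}2-j\Bigr)^2,
\]
and note that $\kappa_r+\kappa_s\le\kappa_{r+s}$.

\subsection{Higgs sheaves}

Higgs fields are defined on $X_{\reg}$ only. Stability means slope stability
with respect to $H$, tested on generically invariant subsheaves as in
\cite[Def.~4.5]{GKPT20}. We call $\theta$ \emph{tame} if there is a resolution
of $X$, isomorphic over $X_{\reg}$ and with snc exceptional divisor, to which
$\sE$ extends as a torsion free sheaf on which $\theta$ has logarithmic poles.
This property passes to direct summands.

\begin{fact}[General hypersurfaces]\label{fact:hyp}
Let $(\sE,\theta)$ be a reflexive Higgs sheaf on $X_{\reg}$. If $m$ is
sufficiently large and divisible and $D\in|mH|$ is general, then $D$ is normal,
$D_{\reg}=D\cap X_{\reg}$, and $\sE|_D$ is reflexive. Tameness is preserved by
restriction to $D$, by Bertini's theorem. Stability and semistability are
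preserved by \cite[Thm.~6.1]{GKPT19}. The map
$\pi_1(D_{\reg})\to\pi_1(X_{\reg})$ is surjective, and bijective if $n\ge3$, by
\cite[Sect.~II.1.2]{GM88}. \qed
\end{fact}

\begin{lem}[Lifting of morphisms]\label{lem:lift}
Let $(\sE,\theta)$ and $(\sE',\theta')$ be reflexive Higgs sheaves on $X_{\reg}$.
For $m\gg0$ and general $D\in|mH|$, restriction to $D$ is bijective on morphisms
of Higgs sheaves $\sE\to\sE'$.
\end{lem}
\begin{proof}
The sheaf $\sH=\mathscr Hom(\sE,\sE')$ is reflexive. Hence
$H^i(X,\sH(-D))=0$ for $i\le1$, and $\sH|_D=\mathscr Hom(\sE|_D,\sE'|_D)$. Every
morphism over $D$ thus lifts to a unique sheaf morphism $\varphi$.

The commutator $\theta'\varphi-\varphi\theta$ lies in the finite-dimensional
space $W=H^0(X_{\reg},\sH\otimes\Omega^1)$. Evaluation on $\dim W$ general
tangent vectors is injective on $W$, and for $m\gg0$ a general $D$ is tangent to
such a collection. The commutator therefore vanishes if its restriction to $D$
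does.
\end{proof}

\subsection{Chern numbers}

We use the following properties of Langer's numbers. They determine the numbers
completely.

\begin{fact}[{\cite{Lan22a} and \cite[Thms.~0.2, 0.4]{Lan26}}]\label{fact:Langer}
Let $\sE$ be a reflexive sheaf on $X$.
\begin{enumerate}
\item If $n\ge3$, if $mH$ is very ample and $D\in|mH|$ is very general, then
$\ch_2(\sE|_D)\cdot H^{n-3}=m\ch_2(\sE)\cdot H^{n-2}$, and likewise for $c_1^2$.
\item\label{il:inf} If $n=2$, then $c_1(\sE)^2$ is Mumford's intersection number,
and $\Delta(\sE)$ is the infimum of the numbers $\Delta(\sF')/\deg f$. Here
$f:Z\to X$ is a generically finite surjection from a smooth projective surface,
and $\sF'$ is a vector bundle isomorphic to $f^*\sE$ away from the contracted
curves and finitely many points.
\end{enumerate}
On klt spaces, these are the usual $\bQ$-Chern numbers. \qed
\end{fact}

\subsection{The volume of a singularity}\label{ssec:vol}

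Let $Y$ be a resolution of a normal surface singularity, with reduced snc
exceptional divisor $B$. Represent the nef part of the relative Zariski
decomposition of $K_Y+B$ numerically by an exceptional $\bQ$-divisor $P$. The
\emph{volume} of the singularity is the rational number $-P^2$. It is independent
of $Y$, can be read off the weighted resolution graph, and vanishes if and only
if the singularity is log canonical \cite{Wah90}.

If $Z$ is a codimension-two component of the singular locus of $X$, a fixed
resolution of $X$ induces the same graph on all general transversal slices to
$Z$. This defines $\vol(X,Z)$. For $n\ge3$ and a general member $D$ of a very
ample system $|mH|$, we have $v_H(D)=m\,v_H(X)$.

\subsection{Orbifold surfaces}

An \emph{orbifold surface} is a smooth, proper, two-dimensional Deligne--Mumford
stack with trivial generic stabiliser and projective coarse space. Reflexive
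sheaves on it are locally free. It admits a generically finite cover by a smooth
projective surface, so the Chern numbers of its vector bundles have bounded
denominators.

Let $\iota:C\to Z$ be a smooth, possibly stacky curve in an orbifold surface, and
let $\sQ$ be a bundle of rank $m$ on $C$. Riemann--Roch for $\iota$ gives
\begin{equation}\label{eq:GRR}
\ch(\iota_*\sQ)=\iota_*\Bigl(\ch(\sQ)\frac{1-e^{-C}}{C}\Bigr),\qquad
\ch_2(\iota_*\sQ)=\deg\sQ-\frac m2\,C^2 .
\end{equation}
The \emph{slopes} $\mu_1\ge\dots\ge\mu_m$ of $\sQ$ are its Harder--Narasimhan
slopes, listed with multiplicity. In characteristic zero, semistability is
preserved by finite covers and tensor operations. In particular, the largest
slope of $\bigwedge^k\sQ$ is $\mu_1+\dots+\mu_k$.

\part{Existence of harmonic bundle structures}\label{part:1}

\section{Harmonic bundles}\label{sec:harm}

A \emph{harmonic bund} is a Higgs bundle with a Hermitian metric $h$ for which
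the connection $\partial_h+\bar\partial+\theta+\theta^h$ is flat. It is
\emph{tame} if it extends to a logarithmic Higgs bundle on an snc
compactification, and \emph{purely imaginary} if moreover the residues have
purely imaginary eigenvalues. Both are properties of the Higgs bundle. We call a
reflexive Higgs sheaf on $X_{\reg}$ \emph{harmonic} if it is locally free there
and admits such a metric $h$.

\subsection{Existence and uniqueness}

\begin{fact}\label{fact:JZM}
A semisimple flat bundle on a smooth quasi-projective variety underlies a tame,
purely imaginary harmonic bundle, and the operators $\bar\partial$ and $\theta$
of this bundle are uniquely determined. See \cite{JZ97},
\cite[Thm.~25.28]{Moc07} and \cite[Thm.~3.13]{GKPT20}. On a smooth projective
curve, harmonic bundles induce an equivalence between semisimple flat bundles and
polystable Higgs bundles of degree zero \cite[Cor.~1.3]{Sim92}. \qed
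\end{fact}

\begin{fact}[{Mochizuki, \cite[Thms.~1.4 and 6.5]{Moc06}}]\label{fact:Moc}
Let $Y$ be a smooth projective surface, $B$ an snc divisor and $A$ an ample
divisor.
\begin{enumerate}
\item\label{il:M1} An $A$-stable, logarithmic, parabolic Higgs bundle of rank $r$
on $(Y,B)$ has parabolic Chern numbers $\ch_2\le c_1^2/2r$.
\item\label{il:M2} If in addition $c_1\cdot A=\ch_2=0$, it has a harmonic metric
over $Y\setminus B$.
\item\label{il:M3} Every tame harmonic bundle on $Y\setminus B$ extends to a
parabolic bundle with real weights and $\ch_2=0$. \qed
\end{enumerate}
\end{fact}

Parabolic Chern numbers depend polynomially on the weights. Parabolic bundles
with weights in $\frac1N\bZ$ are the same as bundles on the stack $Y_N$ of $N$-th
roots of the components of $B$, and the Chern characters agree \cite{IS08}.

\subsection{Harmonic bundles on smooth loci}

Since $X_{\reg}$ contains many complete curves, growth conditions hold
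automatically.

\begin{prop}[Automatic tameness]\label{prop:auto}
Every harmonic bundle on $X_{\reg}$ is tame and purely imaginary, and its flat
bundle is semisimple. Its Higgs bundle is algebraic, is determined by the flat
bundle, and is polystable of degree zero. It is stable if and only if the flat
bundle is simple.
\end{prop}
\begin{proof}
A general complete intersection curve $\Gamma$ lies in $X_{\reg}$, and
$\pi_1(\Gamma)\to\pi_1(X_{\reg})$ is onto. The flat bundle is semisimple on
$\Gamma$, and hence on $X_{\reg}$. Fact~\ref{fact:JZM} equips it with a tame,
purely imaginary harmonic structure, with operators $\bar\partial'$ and
$\theta'$. By uniqueness on $\Gamma$, the tensors $\bar\partial-\bar\partial'$
and $\theta-\theta'$ vanish on vectors tangent to $\Gamma$. As $\Gamma$ varies,
these vectors are dense. The two Higgs structures are therefore equal.

By tameness, the bundle extends coherently to $X^{an}$. Holomorphic morphisms
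over $X_{\reg}$ extend to the reflexive extensions. By GAGA, the Higgs bundle
thus has a unique algebraic structure.

The degree is zero, because this is so on $\Gamma$. If the flat bundle is simple,
then so is its restriction to every general $\Gamma$. The Higgs bundle is then
stable on these curves, and hence on $X_{\reg}$. In general, decompose the flat
bundle into simple summands. By uniqueness, the Higgs bundle is the direct sum of
the associated stable Higgs bundles.
\end{proof}

\section{Extensions of Higgs sheaves across surface singularities}\label{sec:ext}

In this section, $S$ is a normal projective surface, $v(S)$ is the sum of the
volumes of its singular points, and $(\sE,\theta)$ is a Higgs bundle of rank $r$
on $S_{\reg}$.

\subsection{The orbifold model}

\begin{construction}\label{cons:model}
Let $\rho:Y\to S$ be a projective resolution, isomorphic over $S_{\reg}$, with
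reduced snc exceptional divisor $B$. The $(K_Y+B)$-minimal model program over $S$
ends with a dlt pair $(Y',B')$. A point of this pair is an snc point, a quotient
singularity away from $B'$, or a quotient of $(\bC^2,\{z_1=0\})$ by a cyclic
group acting freely off the origin \cite[Sect.~4.1]{KM98}. So $Y'$ is the coarse
space of an orbifold surface $\cY$ with isolated stacky points, on which $B'$
defines an snc divisor $C=\sum_{i\in I}C_i$. The intersection matrix of the $C_i$
is negative definite.

Define a $\bQ$-divisor $P$ supported on $C$ by $P\cdot C_i=(K_\cY+C)\cdot C_i$.
The pull-back of $K_{Y'}+B'$ is the relatively nef part of $K_Y+B$, so
\[
P\cdot C_i\ge0\quad\text{for all }i,\qquad\text{and}\qquad v(S)=-P^2.
\]
Write $\Omega:=\Omega^1_\cY(\log C)$. We have residue sequences
\begin{equation}\label{eq:res}
0\to\sO_{C_i}(K_\cY+C)\to\Omega|_{C_i}\to\sO_{C_i}\to0,
\end{equation}
whose outer terms both have degree at most $P\cdot C_i$.

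Let $\cY_N\to\cY$ be the stack of $N$-th roots of the $C_i$. It contains smooth
curves $C_{i,N}$ of class $\frac1NC_i$. Its logarithmic cotangent bundle is the
pull-back of $\Omega$, which we again denote by $\Omega$. If $M$ is sufficiently
divisible, then $Y\to Y'$ lifts to a morphism $Y_M\to\cY_N$, by Abhyankar's
lemma.
\end{construction}

\begin{defn}[Extensions]
An \emph{extension} of $\sE$ is a vector bundle $\sG$ on some $\cY_N$, together
with an identification $\sG|_{S_{\reg}}=\sE$. We do not distinguish $\sG$ from
its pull-backs to higher root stacks. We call $\sG$ \emph{invariant} if
$\theta(\sG)\subseteq\sG\otimes\Omega$. The slopes of $\sG|_{C_{i,N}}$,
multiplied by $N$, are denoted by $\mu_{i1}(\sG)\ge\dots\ge\mu_{ir}(\sG)$. We
call $\sG$ \emph{numerically flat} if all $\mu_{ij}(\sG)$ vanish.
\end{defn}

The numbers $\mu_{ij}(\sG)$ do not depend on $N$, and
$\sum_j\mu_{ij}(\sG)=c_1(\sG)\cdot C_i$.

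\begin{rem}\label{rem:inv}
An extension on $\cY$ amounts to a lattice over the local ring of each $C_i$, and
invariance is a condition on these lattices. If $\theta$ is tame, pull-back to a
common resolution shows that invariant lattices exist. They also exist if
$\theta$ is nilpotent. Indeed, the components of $\theta$ in a basis of $\Omega$
commute, so they generate a finite algebra over the local ring, which we may
apply to any lattice.
\end{rem}

\subsection{Comparison of Chern characters}

The next lemma replaces the non-explicit discriminant estimate of
\cite[Sect.~1]{Lan26} by a sharp one.

\begin{lem}[Comparison inequality]\label{lem:comp}
Let $C_i$ be finitely many smooth irreducible curves on an orbifold surface. Let
$\sF$ and $\sG$ be bundles of rank $r$ that are identified outside
$\bigcup C_i$. Let $\mu_{i1}\ge\dots\ge\mu_{ir}$ be the slopes of $\sG|_{C_i}$.
Let $s_{i1}\ge\dots\ge s_{ir}$ be the elementary divisors along $C_i$, so that in
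a chart at a general point of $C_i$ we have $\sF=\bigoplus_j\sO(s_{ij}C_i)\,e_j$
for a basis $(e_j)$ of $\sG$. With $T_j:=\sum_is_{ij}C_i$, we have
\begin{equation}\label{eq:comp}
\ch_2(\sF)-\ch_2(\sG)\le\sum_{i,j}s_{ij}\mu_{ij}+\frac12\sum_jT_j^2 .
\end{equation}
\end{lem}
\begin{proof}
For an integral divisor $D=\sum d_iC_i$, put $\sF_D:=\sF\cap\sG(D)$. This sheaf
is reflexive, hence locally free. Its elementary divisors are given by the
coefficientwise minima $\min(D,T_j)$. If $D\le T_r$, then $\sF_D=\sG(D)$, and
\eqref{eq:comp} holds for $\sF_D$ with equality. If $D\ge T_1$, then
$\sF_D=\sF$. It therefore suffices to compare the two sides of \eqref{eq:comp}
as we pass from $D-C_i$ to $D$.

Put $T_j':=\min(D,T_j)$, and let $m$ be the number of indices $j$ with
$s_{ij}\ge d_i$. The right hand side increases by
\begin{equation}\label{eq:incr}
\sum_{j\le m}\Bigl(\mu_{ij}+T_j'\cdot C_i-\frac12C_i^2\Bigr).
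\end{equation}
The quotient $\sQ:=\sF_D/\sF_{D-C_i}$ is the image of $\sF_D$ in
$\sG(D)|_{C_i}$. It is a bundle of rank $m$ on $C_i$, and we may assume that
$m>0$. Checking at the general point of each curve, we find an inclusion
\[
\textstyle\bigwedge^m\sF_D\subseteq\bigl(\bigwedge^m\sG\bigr)(T_1'+\dots+T_m').
\]
Generically, its restriction to $C_i$ is the $m$-th exterior power of
$\sF_D|_{C_i}\to\sG(D)|_{C_i}$. The restriction therefore factors through an
injection of $\det\sQ$, and we obtain
$\deg\sQ\le\sum_{j\le m}(\mu_{ij}+T'_j\cdot C_i)$. By \eqref{eq:GRR}, the left
hand side of \eqref{eq:comp} increases by at most \eqref{eq:incr}.
\end{proof}

For two extensions on $\cY_N$, inequality \eqref{eq:comp} keeps its form, with
$\mu_{ij}=\mu_{ij}(\sG)$ and $s_{ij}\in\frac1N\bZ$. Fixing $\sG$ and using
negative definiteness, we see that $\ch_2$ is bounded above on the set of all
extensions of $\sE$.

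\subsection{Maximal extensions}

\begin{prop}[Existence of maximal extensions]\label{prop:max}
If $(\sE,\theta)$ has an invariant extension, then $\ch_2$ attains a maximum on
the set of all invariant extensions.
\end{prop}
\begin{proof}
\emph{Step 1: Parabolic description.} Let $\sG$ be an extension on $\cY_N$. For
$t\in[0,1)^I$, let $\sG_t$ be the push-forward to $\cY$ of
$\sG(\sum\lfloor Nt_i\rfloor C_{i,N})$. The lattice of $\sG_t$ along $C_i$
depends only on $t_i$, and increases with $t_i$. So $\sG$ is described by chains
of lattices
\[
\Lambda_{i,0}\subseteq\dots\subseteq\Lambda_{i,r}\subseteq\Lambda_{i,0}(C_i)
\]
and rational numbers $\ell_{i,k}\ge0$ with $\sum_k\ell_{i,k}=1$. Here
$\ell_{i,k}$ is the length of the interval of values $t_i$ assigned to
$\Lambda_{i,k}$. Conversely, any such data define an extension. Since $\Omega$
is pulled back from $\cY$, the invariant extensions are those that can be
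described by invariant lattices.

\emph{Step 2: A formula for $\ch_2$.} We use the formula of Iyer and Simpson
\cite{IS08},
\begin{equation}\label{eq:IS}
\ch(\sG)\int_{[0,1)^I}e^{-\sum t_iC_i}\,dt
=\int_{[0,1)^I}e^{-\sum t_iC_i}\ch(\sG_t)\,dt .
\end{equation}
To verify it over an orbifold, push forward along one root at a time. We may then
assume that there is a single curve $\iota:C\to\cY$. The bundle $\sG_0|_C$ has a
flag with graded pieces $\Gr_w$, where $w\in[0,1)$ is the order of the poles that
$\sG$ allows. Filtering by pole order and applying \eqref{eq:GRR} gives
\[
\ch(\sG)=\ch(\sG_0)+\sum_w\iota_*\Bigl(\ch(\Gr_w)\frac{e^{wC}-1}{C}\Bigr).
\]
The same holds for $\sG_t$, with $\lfloor w+t\rfloor$ in place of $w$ in the
exponent. Now \eqref{eq:IS} follows from the identity
$\int_0^1e^{(\lfloor w+t\rfloor-t)x}dt=e^{wx}\int_0^1e^{-tx}dt$.

For $k\in\{0,\dots,r\}^I$, let $\sG[k]$ be the extension on $\cY$ with lattices
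$\Lambda_{i,k_i}$. Let $n_i(t_i)$ be the colength of $\Lambda_{i,0}$ in the
lattice of $\sG_t$, so that $c_1(\sG_t)=c_1(\sG[0])+\sum n_i(t_i)C_i$. Multiply
\eqref{eq:IS} by $e^{\sum C_i/2}$ and take the terms of degree two. This gives
\begin{equation}\label{eq:ch2}
\ch_2(\sG)=\sum_k\Bigl(\prod_i\ell_{i,k_i}\Bigr)\ch_2(\sG[k])
-\sum_iC_i^2\int_0^1\Bigl(t-\frac12\Bigr)n_i(t)\,dt .
\end{equation}

For fixed lattices, \eqref{eq:ch2} is a rational polynomial of degree at most two
on the polytope of all $(\ell_{i,k})$. This is clear for the second sum. For the
first, recall that no three of the $C_i$ meet. The cube of inclusions obtained by
varying three of the $k_i$ thus has an exact total complex. So the third mixed
differences of $k\mapsto\ch_2(\sG[k])$ vanish, and this function is a sum of
terms that each involve at most two of the $k_i$.

\emph{Step 3: Maximising sequences.} Take a sequence of invariant extensions
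$\sG^\nu$ along which $\ch_2$ tends to its supremum. The numbers
$\ch_2(\sG^\nu[k])$ are bounded above. They have bounded denominators, because
the bundles $\sG^\nu[k]$ live on $\cY$. After passing to a subsequence, they are
therefore non-increasing in $\nu$ for every $k$. We may also assume that the
colengths of $\Lambda_{i,0}$ in the $\Lambda_{i,k}$ are independent of $\nu$.

Replace the lattices of $\sG^\nu$ by those of the first member of the sequence,
and keep the numbers $\ell_{i,k}$. By \eqref{eq:ch2}, this does not decrease
$\ch_2$. The supremum is thus the maximum of a single rational quadratic
polynomial on a compact rational polytope. A maximum point is a critical point
in the relative interior of some face. The critical points on the span of that
face form a rational affine subspace, on which the polynomial is constant. Hence
the maximum is attained at a rational point.
\end{proof}

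An invariant extension as in Proposition~\ref{prop:max} is called \emph{maximal}.
The last part of the next proof is the familiar bound for the instability of a
semistable Higgs bundle on a curve, as in \cite{Nit91}.

\begin{lem}[Slopes of maximal extensions]\label{lem:slopes}
A maximal invariant extension $\sG$ satisfies
\[
\sum_j\mu_{ij}(\sG)=0\quad\text{and}\quad
\mu_{ij}(\sG)-\mu_{i,j+1}(\sG)\le P\cdot C_i
\]
for all $i$ and all $j<r$. If $\theta=0$, then $\sG$ is numerically flat.
\end{lem}
\begin{proof}
The extensions $\sG(\varepsilon C_i)$ are invariant for all $\varepsilon\in\bQ$.
Maximality gives $c_1(\sG)\cdot C_i=0$.

Let $\sS\subseteq\sG|_{C_{i,N}}$ be a subbundle with
$\theta(\sS)\subseteq\sS\otimes\Omega$. The number $d:=N\deg\sS$ does not change
when we replace $N$ by a multiple. The preimage $\sG'$ of $\sS(C_{i,N})$ in
$\sG(C_{i,N})$ is an invariant extension, and \eqref{eq:GRR} gives
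\[
0\ge\ch_2(\sG')-\ch_2(\sG)=\frac dN+\frac{\rank\sS}{2N^2}\,C_i^2 .
\]
Letting $N$ grow, we find $d\le0$.

A proper, non-zero step $\sS$ of the Harder--Narasimhan filtration has positive
degree, and so is not invariant. This settles the case $\theta=0$. In general, if
$\sS$ has rank $j$, we obtain a non-zero map
$\sS\to(\sG|_{C_{i,N}}/\sS)\otimes\Omega$. Comparing slopes with the help of
\eqref{eq:res} gives $\mu_{ij}(\sG)\le\mu_{i,j+1}(\sG)+P\cdot C_i$.
\end{proof}

\begin{prop}[The numerically flat extension]\label{prop:flat}
Every reflexive sheaf $\sE$ on $S$ has a unique numerically flat extension $\sF$,
defined on some $\cY_N$. It has the following properties.
\begin{enumerate}
\item\label{il:f1} Let $f:Z\to\cY_N$ be a surjection of orbifold surfaces such
that the curves contracted by $Z\to S$ are smooth. If a bundle $\sF'$ agrees with
$f^*\sF$ outside these curves, then $\ch_2(\sF')\le\ch_2(f^*\sF)$ and
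$\Delta(\sF')\ge\Delta(f^*\sF)$.
\item\label{il:f2} We have $c_1(\sF)^2=c_1(\sE)^2$ and $\ch_2(\sF)=\ch_2(\sE)$.
\item\label{il:f3} If $\sE'\subseteq\sE$ is saturated, then
$\ch_2(\sE)\le\ch_2(\sE')+\ch_2((\sE/\sE')^{**})$. Equality holds if $\sE'$ is a
direct summand.
\end{enumerate}
\end{prop}
\begin{proof}
Existence follows from Proposition~\ref{prop:max} and Lemma~\ref{lem:slopes},
applied with $\theta=0$.

In \ref{il:f1}, the bundle $f^*\sF$ is semistable of degree zero on every
contracted curve. These curves have a negative definite intersection matrix.
Lemma~\ref{lem:comp} gives
$\ch_2(\sF')-\ch_2(f^*\sF)\le\frac12\sum T_j^2\le0$. Equality throughout forces
all $T_j$ to vanish, which also proves uniqueness. Since
$c_1(\sF')^2=c_1(f^*\sF)^2+(\sum T_j)^2$, we obtain
\[
\Delta(\sF')-\Delta(f^*\sF)\ge\Bigl(\sum T_j\Bigr)^2-r\sum T_j^2
=-\sum_{j<k}(T_j-T_k)^2\ge0 .
\]

The class $c_1(\sF)$ is orthogonal to the $C_i$, so it is Mumford's pull-back of
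$c_1(\sE)$. Every cover in \ref{il:inf} is dominated by a smooth projective
surface to which \ref{il:f1} applies. On that surface, the pull-back of $\sF$ is
one of the bundles allowed in \ref{il:inf}. Hence $\Delta(\sE)=\Delta(\sF)$,
which proves \ref{il:f2}.

For \ref{il:f3}, let $\sF'\subseteq\sF$ be the saturated subsheaf that extends
$\sE'$. Then $\ch_2(\sF)\le\ch_2(\sF')+\ch_2((\sF/\sF')^{**})$, and we apply
\ref{il:f1} and \ref{il:f2} to both terms. Finally, a direct sum of numerically
flat extensions is numerically flat.
\end{proof}

\subsection{The effect of the Higgs field}

\begin{thm}[Volume bound]\label{thm:local}
A maximal invariant extension $\sG$ of $(\sE,\theta)$ satisfies
$c_1(\sG)^2=c_1(\sE)^2$ and
\[
0\le\ch_2(\sE)-\ch_2(\sG)\le\kappa_r\,v(S).
\]
\end{thm}
\begin{proof}
By Lemma~\ref{lem:slopes}, $c_1(\sG)$ is Mumford's pull-back of $c_1(\sE)$. The
lower bound follows from Proposition~\ref{prop:flat}.

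For the upper bound, apply Lemma~\ref{lem:comp} to $\sG$ and to the numerically
flat extension $\sF$. Put $a_j:=\frac{r+1}2-j$. For fixed $i$,
Lemma~\ref{lem:slopes} says that the sequence $a_jP\cdot C_i-\mu_{ij}(\sG)$ is
non-increasing in $j$ and has sum zero. The sequence $s_{ij}$ is also
non-increasing in $j$. Chebyshev's sum inequality therefore gives
\[
\sum_js_{ij}\,\mu_{ij}(\sG)\le\sum_js_{ij}\,a_j\,P\cdot C_i .
\]
Summing over $i$ and completing the square, we find
\[
\ch_2(\sF)-\ch_2(\sG)\le\sum_j\Bigl(a_jP\cdot T_j+\frac12T_j^2\Bigr)
=\frac12\sum_j(T_j+a_jP)^2-\kappa_rP^2 .
\]
The squares are non-positive, and $-P^2=v(S)$.
\end{proof}

\begin{prop}[A characterisation of log canonical surfaces]\label{prop:lc}
The surface $S$ is log canonical if and only if, for every Higgs bundle on
$S_{\reg}$, the numerically flat extension is invariant.
\end{prop}
\begin{proof}
Suppose that $P=0$. By \eqref{eq:res}, the bundle
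$\sH:=\mathscr End(\sF)\otimes\Omega$ has non-positive slopes on every
$C_{i,N}$. Let $D$ be the polar divisor of the rational section $\theta$ of
$\sH$. If $D\neq0$, then $D^2<0$, so some component $C_{i,N}$ of $D$ has
$D\cdot C_i<0$. Then $\theta$ induces a non-zero section of
$\sH(D)|_{C_{i,N}}$, although all slopes of this bundle are negative. Hence
$D=0$.

Conversely, consider $\sE=\sO_S\oplus\Omega^{[1]}_S$ with
$\theta(f,\alpha)=(1,0)\otimes\alpha$. Its numerically flat extension is
$\sO\oplus\sF_0$, where $\sF_0$ is that of $\Omega_S^{[1]}$. Invariance means
that $\sF_0\subseteq\Omega$. The determinant of this inclusion vanishes along an
effective divisor $D$, supported on $C$, with $D\cdot C_i=P\cdot C_i\ge0$ for all
$i$. Thus $D^2\ge0$, which gives $D=0$ and $P=0$.
\end{proof}

\section{Existence of harmonic structures}\label{sec:proof}

We prove Theorem~\ref{thm:main} in five steps. Steps~1 and 2 concern a surface
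$X=S$, and use the notation of Construction~\ref{cons:model}.

\subsection*{Step 1: Stable sheaves with an invariant extension}

\begin{claim}\label{claim:surf}
Suppose that $(\sE,\theta)$ is stable and has an invariant extension. Then
\ref{il:ineq} holds. If moreover $c_1(\sE)\cdot H=0$ and
$\ch_2(\sE)=\kappa_rv(S)$, then $(\sE,\theta)$ is harmonic.
\end{claim}
\begin{proof}
Let $\sG$ be a maximal invariant extension. Its pull-back along $Y_M\to\cY_N$ is
a logarithmic parabolic Higgs bundle on $(Y,B)$ with the same Chern numbers. This
bundle is stable with respect to $\rho^*H$. The slopes of its subsheaves with
respect to $\rho^*H$ lie in $\frac1{r!}\bZ$, and their slopes with respect to a
fixed ample divisor $A$ are bounded above. It is therefore stable with respect to
the ample divisor $m\rho^*H+A$ for $m\gg0$. Theorem~\ref{thm:local} and
\ref{il:M1} give
\[
\ch_2(\sE)-\kappa_rv(S)\le\ch_2(\sG)\le\frac{c_1(\sG)^2}{2r}
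=\frac{c_1(\sE)^2}{2r}.
\]
Under the additional hypotheses, the left hand side is zero and
$c_1(\sG)\cdot\rho^*H=0$. The Hodge index theorem then forces
$c_1(\sG)\equiv0$, so that $\ch_2(\sG)=0$. We conclude by \ref{il:M2}.
\end{proof}

\subsection*{Step 2: Degeneration to a nilpotent Higgs field}

A Higgs field that is not tame need not have an invariant extension. We get
around this with Simpson's destabilising modifications \cite{Sim10}; see also
\cite{Lan14}. Call a finite, decreasing filtration $F^\bullet$ of $\sE$ by
saturated subsheaves \emph{transverse} if
$\theta(F^p)\subseteq F^{p-1}\otimes\Omega^1_{S_{\reg}}$ for all $p$. The graded
sheaf $\Gr_F\sE$ then carries a nilpotent Higgs field.

\begin{claim}\label{claim:gr}
If $(\sE,\theta)$ is semistable, then $\Gr_F\sE$ is semistable for some
transverse filtration.
\end{claim}
\begin{proof}
Let $\mu$ be the slope of $\sE$. For a transverse filtration, put
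\[
w(F):=\sum_p\bigl(\deg F^p-\mu\rank F^p\bigr)\in\tfrac1r\bZ .
\]
If $F^p=F^{p-1}$, then $F^p$ is invariant, and its term is non-positive. There
are at most $r$ other terms, and these are bounded above independently of $F$. We
may therefore choose $F$ with $w(F)$ maximal.

Suppose that $\Gr_F\sE$ is not semistable. The $\bC^*$-action given by the
grading rescales the Higgs field, so the maximal destabilising Higgs subsheaf is
graded, say $\sS=\bigoplus\sS^p$. Let $G^{p+1}$ be the preimage of $\sS^p$ in
$F^p$. Since $\sS$ is saturated and invariant, $G^\bullet$ is a transverse
filtration. It satisfies $w(G)=w(F)+\deg\sS-\mu\rank\sS>w(F)$, a contradiction.
\end{proof}

\subsection*{Step 3: Proof of \ref{il:ineq}}

Facts~\ref{fact:hyp} and \ref{fact:Langer} allow us to assume that $X=S$ is a
surface. Choose $F$ as in Claim~\ref{claim:gr}. Let $\sE_k$ be the reflexive
hulls of the Jordan--H\"older factors of the Higgs sheaf $\Gr_F\sE$, and let
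$r_k$ be their ranks. They are stable with nilpotent Higgs fields. By
Remark~\ref{rem:inv}, Claim~\ref{claim:surf} applies to them. Together with
\ref{il:f3}, it gives
\[
\ch_2(\sE)\le\sum_k\ch_2(\sE_k)
\le\sum_k\frac{c_1(\sE_k)^2}{2r_k}+\sum_k\kappa_{r_k}v(S).
\]
All $\sE_k$ have the same slope. The Hodge index theorem for Mumford's
intersection form yields
\[
\sum_k\frac{c_1(\sE_k)^2}{r_k}-\frac{c_1(\sE)^2}r
=\sum_kr_k\Bigl(\frac{c_1(\sE_k)}{r_k}-\frac{c_1(\sE)}r\Bigr)^2\le0 .
\]
Since $\sum\kappa_{r_k}\le\kappa_r$, this proves \ref{il:ineq}. Using the Hodge
index theorem once more, we see that in any dimension a semistable Higgs sheaf
of degree zero satisfies
\begin{equation}\label{eq:deg0}
\ch_2(\sE)\cdot H^{n-2}\le\kappa_r\,v_H(X).
\end{equation}

\subsection*{Step 4: Proof of \ref{il:conv}}

By Proposition~\ref{prop:auto} and \eqref{eq:deg0}, only the lower bound for
$\ch_2$ remains. Harmonic metrics restrict to submanifolds, so we may again
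assume that $X=S$ is a surface. By \ref{il:M3}, the bundle $\sE$ has a parabolic
extension to $(Y,B)$ with $\ch_2=0$. Approximate its weights by rational numbers.
This gives bundles on root stacks $Y_M$ that extend $\sE$ and whose $\ch_2$ is
arbitrarily close to zero. By \ref{il:f1} and \ref{il:f2}, each of these numbers
is at most $\ch_2(\sE)$. Hence $\ch_2(\sE)\ge0$.

\subsection*{Step 5: Proof of \ref{il:ex}}

By Proposition~\ref{prop:auto}, it suffices to show that $(\sE,\theta)$ is
harmonic. The number $\ch_2\cdot H^{n-2}$ is additive in direct sums, by
\ref{il:f3} and Fact~\ref{fact:Langer}. By \eqref{eq:deg0} and the
superadditivity of $\kappa_r$, every stable summand again satisfies the
hypotheses. We may thus assume that $(\sE,\theta)$ is stable.

If $n=2$, an invariant extension exists. This is Remark~\ref{rem:inv} when
$\theta$ is tame, and Proposition~\ref{prop:lc} when $v_H(X)=0$.
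Claim~\ref{claim:surf} then completes the proof.

Let $n\ge3$. Choose very general hypersurfaces $D_1,\dots,D_{n-2}$ one after the
other, as in Facts~\ref{fact:hyp} and \ref{fact:Langer}. Put
$X_k:=D_1\cap\dots\cap D_k$ and $X_0:=X$. The hypotheses pass to each $X_k$, so
$(\sE,\theta)$ is harmonic on the smooth locus of the surface $X_{n-2}$. By
Fact~\ref{fact:hyp}, the associated local system extends to a simple local system
$\mathsf L$ on $X_{\reg}$. Let $(\sE',\theta')$ be the harmonic Higgs bundle on
$X_{\reg}$ that Fact~\ref{fact:JZM} attaches to $\mathsf L$. We will show that
$(\sE,\theta)\cong(\sE',\theta')$.

Since $\sE'$ was constructed from the $D_k$, we cannot apply
Lemma~\ref{lem:lift} to these hypersurfaces. Instead, choose further very general
hypersurfaces $D'_1,\dots,D'_{n-2}$ successively, of sufficiently large and
divisible degrees, and put $X'_j:=D'_1\cap\dots\cap D'_j$ and $X'_0:=X$. We
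impose the following finitely many conditions on $D'_j$.
\begin{itemize}
\item Its restriction to each $X_k\cap X'_{j-1}$ of dimension at least two
satisfies Facts~\ref{fact:hyp} and \ref{fact:Langer} for $(\sE,\theta)$.
\item Its restriction to $X'_{j-1}$ satisfies Lemma~\ref{lem:lift} for all four
ordered pairs formed from the restrictions of $\sE$ and $\sE'$, and these sheaves
stay reflexive on $X'_j$.
\end{itemize}
For $0\le k\le n-2$, consider the surface $S_k:=X_k\cap X'_{n-2-k}$. As before,
$(\sE,\theta)$ is harmonic on the smooth locus of $S_k$, and yields a local
system $\mathsf L_k$ on $X_{\reg}$. We have $\mathsf L_{n-2}=\mathsf L$.

Consecutive surfaces $S_k$ and $S_{k+1}$ meet in the smooth projective curve
\[
\Gamma_k:=X_{k+1}\cap X'_{n-2-k}\subset X_{\reg}.
\]
On $\Gamma_k$, the local systems $\mathsf L_k$ and $\mathsf L_{k+1}$ both
correspond to $(\sE,\theta)|_{\Gamma_k}$, and are therefore isomorphic. Since
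$\pi_1(\Gamma_k)\to\pi_1(X_{\reg})$ is onto, we get
$\mathsf L_k\cong\mathsf L_{k+1}$. Hence $\mathsf L_0\cong\mathsf L$.

By Proposition~\ref{prop:auto}, the restrictions of $(\sE,\theta)$ and
$(\sE',\theta')$ to $S_0=X'_{n-2}$ are isomorphic. Lemma~\ref{lem:lift} lifts the
isomorphism and its inverse step by step to $X$. By uniqueness, the lifts are
mutually inverse. This finishes the proof of Theorem~\ref{thm:main}. \qed

\part{Applications}\label{part:2}

\section{Proof of Corollary~\ref*{cor:NAH}, the correspondence on smooth loci}
\label{sec:NAH}

Fact~\ref{fact:JZM} assigns a Higgs bundle to every semisimple local system on
$X_{\reg}$. A flat morphism commutes with $\bar\partial$ and $\theta$ along every
general complete intersection curve, and hence everywhere. The assignment is
therefore a functor. By Theorem~\ref{thm:lc}, it takes values in the stated
category and is essentially surjective.

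The functor is additive and $\bC$-linear, and sends simple local systems to
stable Higgs bundles. A morphism between simple local systems, or between stable
Higgs bundles of degree zero, is zero or invertible, and endomorphisms are
scalars. For full faithfulness, it remains to see that local systems with
isomorphic Higgs bundles are isomorphic. This holds on a general complete
intersection curve, whose fundamental group surjects onto $\pi_1(X_{\reg})$. \qed

\section{Examples and positivity of reflexive differentials}\label{sec:ex}

\subsection{Proof of Theorem~\ref*{thm:sharp}}

Regard $S_0$ as an affine surface with an effective $\bC^*$-action. The quotient
$\Gamma:=[(S_0\setminus x)/\bC^*]$ is a smooth, proper orbifold curve. The
surface $S_0\setminus x$ is the complement of the zero section in a line bundle
$\sN$ of negative degree on $\Gamma$, see \cite{Pin77}. Let $p:\cY\to\Gamma$ be
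the projective completion of $\sN$, with zero section $C$. The stacky points of
$\cY$ are isolated and have cyclic stabilisers. Contracting $C$ in the coarse
space gives the weighted projective cone $S'$. Its singularities are $x$ and
cyclic quotient points at infinity.

We have $(K_\cY+C)\cdot C=\deg K_\Gamma$. If this were non-positive, then $C$
would have discrepancy at least $-1$, and $x$ would be log canonical. So $\Gamma$
is hyperbolic, and $(\cY,C)$ has all the properties listed in
Construction~\ref{cons:model}. Write $v:=v(S')=-P^2$.

Let $\sL\subseteq\Omega^{[1]}_{S'}$ be the reflexive sheaf defined by
$p^*K_\Gamma$. Since $p^*K_\Gamma\cdot C=P\cdot C$, its numerically flat
extension has class $p^*K_\Gamma-P$. Therefore
\begin{equation}\label{eq:L}
c_1(\sL)^2=(p^*K_\Gamma-P)^2=-P^2=v .
\end{equation}

For odd $r$, consider the Higgs bundle
\[
K_\Gamma^{(r-1)/2}\oplus K_\Gamma^{(r-3)/2}\oplus\dots\oplus K_\Gamma^{-(r-1)/2}
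\]
whose Higgs field is given by the identities
$K_\Gamma^a=K_\Gamma^{a-1}\otimes K_\Gamma$. If $\Gamma$ is an ordinary curve, a
theta characteristic defines this bundle for even $r$ too. The hyperbolic metric
makes it harmonic. Its monodromy is the $(r-1)$-st symmetric power of the
uniformising representation \cite{Hit87}, and is therefore simple.

Let $(\sE_r,\theta_r)$ be its pull-back to $S'_{\reg}$. The monodromy stays
simple, because $S'_{\reg}$ contains a $\bC^*$-bundle over $\Gamma$. By
\ref{il:f2} and \eqref{eq:L},
\[
\ch_2(\sE_r)=\frac12\sum_{j=1}^r\Bigl(\frac{r+1}2-j\Bigr)^2v=\kappa_rv .
\]

Since $v$ is rational, there is an odd $s\ge3$ for which $k:=(s^2-1)v/24$ is an
integer. Let $S\to S'$ be the blow-up of $2k$ smooth points, with exceptional
curves $F_1,\dots,F_{2k}$. Choose an ample divisor $H$ that has the same degree
on all $F_j$. The pull-backs of the $(\sE_r,\theta_r)$ to $S$ are harmonic with
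simple monodromy, hence stable by Proposition~\ref{prop:auto}. Their Chern numbers
are unchanged. This proves \ref{il:s1}.

Put $F:=F_1+\dots+F_k-F_{k+1}-\dots-F_{2k}$. Then $F\cdot H=0$ and $F^2=-2k$. The
Higgs bundle $(\sE_s(F),\theta_s)$ is stable, tame and of degree zero, and
\[
\ch_2(\sE_s(F))=\kappa_sv+\frac s2F^2=sk-sk=0 .
\]
It has degree $-s$ on the complete curve $F_1\subset S_{\reg}$, so it is not
harmonic. This proves \ref{il:s2}. \qed

\begin{example}[Tameness is needed in \ref{il:ex}]
Let $\Gamma$ be a smooth curve of genus at least two, and take
$\sN=K_\Gamma^{-1}$. The inverse of the tautological section of $p^*\sN$ is a
one-form $\alpha$ on $S'_{\reg}$. In coordinates $z$ on the base and $t$ on the
fibre, it reads $dz/t$. The Higgs bundle $(\sO,\alpha)$ is stable, and satisfies
the numerical conditions of \ref{il:ex} because $\kappa_1=0$. It is not harmonic,
since $d\alpha\ne0$. As $(\sO,0)$ is harmonic, no condition on the underlying
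sheaf can single out the harmonic bundles among the stable Higgs bundles on this
surface.
\end{example}

\subsection{Proof of Corollary~\ref*{cor:BS}}

Equip $\sE=\sO_X\oplus\sL$ with the Higgs field
$\theta(f,\alpha)=(1,0)\otimes\alpha$. The only saturated invariant subsheaf of
rank one is $\sO_X$. Since $c_1(\sL)\cdot H^{n-1}\ge0$, the Higgs sheaf is
semistable. Inequality \ref{il:ineq} reads
\[
\tfrac14\,c_1(\sL)^2\cdot H^{n-2}\le\tfrac14\,v_H(X).
\]
By \eqref{eq:L}, equality holds for the sheaf defined by $p^*K_\Gamma$ on $S'$,
and for its pull-back to $S$. \qed

\end{document}
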